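\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\overline{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Open question}

\title{On amenability, finite generation and common iterates for semigroups of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a non-exceptional right amenable semigroup of rational maps is always finitely generated and of linear growth. This applies to the semigroup of all maps sharing the measure of maximal entropy with a given non-exceptional map. We also show that a non-exceptional semigroup is left amenable if and only if it embeds into a virtually cyclic group, and that its left and right invariant means then coincide. These results answer two questions of Cabrera and Makienko and prove several conjectures of Pakovich. As an application, two rational maps of degree at least two which have orbits with infinite intersection have a common iterate.
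\end{abstract}

\section{Introduction and statements}

We study right and left amenability for subsemigroups of $Rat$, the semigroup of non-constant rational maps of the Riemann sphere $\CC$ under composition. First, we strengthen the Day--von Neumann type theorem of Cabrera and Makienko \cite{CM2} by showing that right amenability forces finite generation (see Theorem \ref{th.right}). Next, we characterize the left amenable semigroups (see Theorem \ref{th.left}). The latter result rests on a theorem about the curves $R^n(x)=Q^m(y)$, which also solves the orbit intersection problem for rational maps (see Theorem \ref{th.curves} and Corollary \ref{cor.orbits}).

We write $R^n$ for the $n$-th iterate of $R$. A map is \textit{exceptional} if it has degree one, is conjugate to $z^{\pm n}$ or to a Chebyshev polynomial up to sign, or is a Latt\`es map. A semigroup is \textit{non-exceptional} if it has a non-exceptional element. For non-injective $R$, let $\mu_R$ be the measure of maximal entropy and put
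$$E(R)=\{Q\in Rat:\ Q^*\mu_R=\deg(Q)\,\mu_R\}.$$
This semigroup consists of the non-injective maps $Q$ with $\mu_Q=\mu_R$ and the M\"obius maps preserving $\mu_R$. A semigroup $S$ is \textit{right reversible} if $Sa\cap Sb\neq\emptyset$ for all $a,b\in S$, and \textit{left reversible} if $aS\cap bS\neq\emptyset$ for all $a,b\in S$.

The main theorem of \cite{CM2}, which builds on \cite{BHPT}, \cite{CM1} and \cite{PakAmen}, states that conditions (1)--(3) below are equivalent. It relates them to growth under an extra hypothesis: either $S$ is assumed to be finitely generated, or $S$ is assumed to be isomorphic to a non-exceptional semigroup of polynomials. Our first theorem needs neither hypothesis, and finite generation becomes part of the conclusion.

\begin{theorem}\label{th.right}
Let $S<Rat$ be a semigroup containing a non-exceptional map $R$. The following are equivalent:
\begin{enumerate}
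\item $S$ is right amenable.
\item $S\subset E(R)$.
\item $S$ has no free subsemigroup of rank $2$.
\item $S$ is right reversible.
\item There is a finite set $F\subset S$ such that $S=\{X\circ R^k: X\in F,\ k\geq0\}$.
\item $S$ is finitely generated and has linear growth.
\item Every subsemigroup of $S$ is finitely generated.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.ER}
Let $R$ be a non-injective rational map. The semigroup $E(R)$ is finitely generated if and only if $R$ is non-exceptional. In that case there are rational maps $X_1,\dots,X_r$ with
$$E(R)=\{X_i\circ R^k: 1\leq i\leq r,\ k\geq0\}.$$
\end{corollary}

\textbf{Remark}. Corollary \ref{cor.ER} answers Open question 1 in \cite{CM2} and proves Conjecture 3.5 in \cite{PakProb}. For polynomials it follows from \cite{BE} and \cite{SS}. For rational maps, the closest earlier results are that (5) holds for the semigroup of maps commuting with $R$ (Pakovich \cite{PakFin}) and for the semigroup of maps commuting with some iterate of $R$ (Beaumont \cite{BeaCent}). Both semigroups lie in $E(R)$, which can be strictly larger, so Theorem \ref{th.right} contains these two statements. For polynomials, condition (4) was treated in \cite{PakAmen}.

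\medskip

The proof gives a bound for the number of elements of $E(R)$ of a given degree, independent of that degree. The bound comes from a compactness argument, which leaves the following open.

\begin{question}
Can this bound be chosen to depend only on $\deg(R)$?
\end{question}

We turn to left amenability. Let $LIM(S)$ and $RIM(S)$ be the sets of left and right invariant means on $S$.

\begin{theorem}\label{th.left}
Let $S<Rat$ be a non-exceptional semigroup. The following are equivalent:
\begin{enumerate}
\item $S$ is amenable.
\item $S$ is left amenable.
\item $S$ is left reversible.
\item Any two non-injective elements of $S$ have a common iterate.
\item $S$ embeds into a virtually cyclic group.
\item $S$ is cancellative and has no free subsemigroup of rank $2$.
\end{enumerate}
If these conditions hold, then $S$ is finitely generated and $LIM(S)=RIM(S)$.
\end{theorem}

\textbf{Remark}. Theorem \ref{th.left} answers Open question 2 in \cite{CM2} and proves Conjectures 4.3 and 5.1 in \cite{PakProb}. It also shows that Sorensen's conjecture (a right cancellative left amenable semigroup is left cancellative), which is false in general \cite{Klawe}, holds for all non-exceptional semigroups of rational maps.

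The essential new implication is from (3) to (4). Pakovich \cite{PakAmen} proved it for polynomials and for \textit{tame} maps, that is, maps $A$ for which the curve $A(x)=A(y)$ has no component of genus at most one besides the diagonal. The equality $LIM(S)=RIM(S)$ for polynomials and the implication from (6) to (1) appear in \cite{CM2}. Under condition (6), an embedding into a virtually abelian group was obtained in \cite{BeaCent}.

\subsection{The connection with intersections of orbits}

If $Q$ and $R$ lie in a left reversible semigroup, then each curve $R^n(x)=Q^m(y)$ has a component of genus zero. The next theorem shows that much less is enough to produce a common iterate.

\begin{theorem}\label{th.curves}
Let $R$ be a non-exceptional rational map and let $Q$ be a non-injective rational map. Assume that there are a constant $\kappa\geq0$, integers $n_j,m_j\to\infty$, compact connected Riemann surfaces $C_j$ and non-constant holomorphic maps $X_j,Y_j:C_j\to\CC$ such that
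$$R^{n_j}\circ X_j=Q^{m_j}\circ Y_j\quad\text{and}\quad \mathrm{genus}(C_j)\leq\kappa\max\{\deg X_j,\deg Y_j\}.$$
Then $Q$ and $R$ have a common iterate.
\end{theorem}

Thus, if $Q$ and $R$ have no common iterate, the least genus of a component of $R^n(x)=Q^m(y)$ tends to infinity with $\min\{n,m\}$. This proves Conjecture 4.2 in \cite{PakProb}, which concerns genus at most one. The pair $z^2$, $z^3$ shows that the hypothesis on $R$ cannot be dropped.

\begin{corollary}\label{cor.orbits}
Let $Q$ and $R$ be rational maps of degree at least two. If a forward orbit of $Q$ meets a forward orbit of $R$ in an infinite set, then $Q$ and $R$ have a common iterate.
\end{corollary}

\textbf{Remark}. For polynomials this is the theorem of Ghioca, Tucker and Zieve \cite{GTZ1}, \cite{GTZ2}. Pakovich \cite{PakTame} proved it for pairs of tame maps and for pairs of exceptional maps. The general statement is Conjecture 4.4 in \cite{PakProb}, where it is reduced to the conjecture on curves.

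\medskip

The proofs use Levin's theorem on local symmetries of Julia sets \cite{Levin}. As in the work of Levin and Przytycki \cite{LP}, we obtain local maps by composing an inverse branch of one map with another map. We find the branches by a count of critical points in the spirit of \cite{FLM} and \cite{Lyubich}, which works for all elements of $E(R)$ at once. In Theorem \ref{th.curves} the local maps are only approximate symmetries. The main new ingredient is an extension of Levin's theorem to this situation (Proposition \ref{pr.approx}). Its proof combines Levin's rescaling argument with a count of zeros and Harnack's inequality.

\section{Background on amenability and holomorphic dynamics}

\subsection{Amenability of semigroups}

A \textit{mean} on $S$ is a positive normalized linear functional on the bounded functions on $S$, or equivalently a finitely additive probability measure on all subsets of $S$. It is \textit{left invariant} if it takes the same value on $\varphi$ and on $x\mapsto\varphi(sx)$, for all $\varphi$ and all $s\in S$. Right invariance is defined using $x\mapsto\varphi(xs)$. The semigroup is \textit{left amenable}, \textit{right amenable} or \textit{amenable} if it has a left, right or two-sided invariant mean, respectively (see \cite{Day}).

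A left invariant mean gives mass one to every set $aS$. Hence left amenability implies left reversibility, and likewise on the right. Since its elements are surjective, $Rat$ is right cancellative. We will need one result on polynomials, due to Pakovich (\cite{PakAmen}, see also \cite[Section 4]{PakProb}).

\begin{theorem}\label{th.poly}
In a non-exceptional right reversible semigroup of polynomials of degree at least two, all elements have the same measure of maximal entropy.
\end{theorem}

\subsection{Pull-back of measures}

Let $\M$ be the set of probability measures on $\CC$ which are locally of the form $dd^cu$ with $u$ continuous and subharmonic. Such measures have no atoms. For $\nu\in\M$ and a holomorphic map $\sigma:U\to\CC$, the measure $\sigma^*\nu$ is defined locally as $dd^c(u\circ\sigma)$. It vanishes if $\sigma$ is constant, and $\sigma^*\nu(A)=\nu(\sigma(A))$ if $\sigma$ is injective. By continuity of $u$,
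\begin{equation}\label{eq.cont}
\sigma_j\to\sigma\text{ locally uniformly}\quad\Longrightarrow\quad\sigma_j^*\nu\to\sigma^*\nu\text{ weakly on }U.
\end{equation}

For $\nu,\nu'\in\M$ write $\nu-\nu'=dd^cu$ with $u$ continuous on $\CC$, and put $\dist(\nu,\nu')=\max u-\min u$. This is a metric, and convergence in it implies weak convergence. For $Q\in Rat$, the operator $T_Q=Q^*/\deg(Q)$ acts on $\M$ and satisfies
$$T_{P\circ Q}=T_QT_P,\qquad \dist(T_Q\nu,T_Q\nu')=\frac{\dist(\nu,\nu')}{\deg(Q)}.$$
For non-injective $Q$, the measure $\mu_Q$ belongs to $\M$, is fixed by $T_Q$, and its support is the Julia set $J(Q)$. Hence $T_Q^n\nu\to\mu_Q$ for every $\nu\in\M$. The first formula also gives
\begin{equation}\label{eq.factor}
A\in E(R)\ \text{ and }\ A\circ s\in E(R)\quad\Longrightarrow\quad s\in E(R).
\end{equation}
So a semigroup containing $R$ lies in $E(R)$ as soon as its non-injective elements do.

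We call $x$ \textit{totally ramified} for $Q$ if the local degree of $Q$ at $x$ equals $\deg(Q)$. A non-injective map has at most two such points, and every point with finite backward orbit is one of them. A point $x$ is totally ramified for $P\circ Q$ if and only if $x$ is so for $Q$ and $Q(x)$ is so for $P$. Lyubich \cite{Lyubich} proved that iterated preimages equidistribute uniformly on compact sets containing no point with finite backward orbit. This gives the following.

\begin{theorem}\label{th.Lyubich}
If a non-injective rational map $Q$ has no totally ramified point, then $T_Q^n\alpha_n\to\mu_Q$ weakly for every sequence $\alpha_n\in\M$.
\end{theorem}

\subsection{Rigidity of non-exceptional maps}

We use the basic properties of Julia sets freely (see \cite{Milnor}). The next result is \cite[Theorem 1]{Levin}; see also \cite[Theorem 3.1]{JX}.

\begin{theorem}[Levin]\label{th.Levin}
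Let $R$ be non-exceptional and let $U$ be a domain meeting $J(R)$. Let $\sigma_j:U\to\CC$ be holomorphic maps converging locally uniformly to $\sigma$. If $\sigma_j^*\mu_R=c_j\mu_R$ on $U$ with $c_j\to c\in(0,\infty)$, then $\sigma_j=\sigma$ for all large $j$.
\end{theorem}

In \cite{JX} the theorem is stated for injective maps which tend to the identity, preserve $J(R)$, and preserve $\mu_R$ up to a factor. The form above reduces to that one. Indeed, $\sigma^*\mu_R=c\mu_R$ by \eqref{eq.cont}, so $\sigma$ is not constant. As $J(R)$ is perfect, $\sigma$ is injective near some point of $J(R)\cap U$. On a small disc about this point the maps $\sigma^{-1}\circ\sigma_j$ have the required properties for large $j$.

The \textit{characteristic exponent} of a cycle of period $p$ and multiplier $\lambda\neq0$ is $\frac1p\log|\lambda|$. The following is proved in \cite{JXZ}.

\begin{theorem}[Ji, Xie and Zhang]\label{th.exponents}
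The characteristic exponents of a non-exceptional rational map span an infinite-dimensional vector space over $\mathbb{Q}$. In particular, they take infinitely many values.
\end{theorem}

\section{Proofs of the theorems}

We begin with a lemma which is used for both Theorem \ref{th.right} and Theorem \ref{th.curves}.

\begin{lemma}\label{lm.sheet}
Let $C$ be a compact connected Riemann surface and let $X,Y:C\to\CC$ be non-constant holomorphic maps with $\deg Y\leq\deg X$ and $\mathrm{genus}(C)\leq\kappa\deg X$. Let $U_1,\dots,U_N\subset\CC$ be pairwise disjoint open discs, where $N>4\kappa+7$. Then for some $i$ there is a holomorphic map $\xi:U_i\to C$ such that $X\circ\xi=Id$ and $Y\circ\xi$ omits the values $0,1,\infty$.
\end{lemma}

\begin{proof}
Put $a=\deg X$. Let $r_i$ be the number of critical points of $X$ in $X^{-1}(U_i)$, counted with multiplicity, and let $s_i$ be the number of points of $Y^{-1}\{0,1,\infty\}$ in $X^{-1}(U_i)$. By the Riemann--Hurwitz formula $\sum r_i\leq(2+2\kappa)a$, and clearly $\sum s_i\leq3a$. Hence $2r_i+s_i<a$ for some $i$.

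A component of $X^{-1}(U_i)$ on which $X$ has degree $k\geq2$ contains at least $k-1\geq k/2$ critical points. So at least $a-2r_i>s_i$ components are mapped conformally onto $U_i$. One of them misses $Y^{-1}\{0,1,\infty\}$, and we let $\xi$ be the corresponding inverse branch.
\end{proof}

The main step towards Theorem \ref{th.right} is the following bound.

\begin{proposition}\label{pr.count}
Let $R$ be non-exceptional of degree $d$. There is a constant $M$ such that, for every $n\geq0$, the set
$$E_n=\{Q\in E(R): d^n\leq\deg Q<d^{n+1}\}$$
has at most $M$ elements.
\end{proposition}

\begin{proof}
Write $\mu=\mu_R$ and fix disjoint discs $U_1,\dots,U_8$ meeting $J(R)$. Let $\Sigma$ be the set of holomorphic maps $\sigma:U_i\to\C\setminus\{0,1\}$, $1\leq i\leq8$, such that $\sigma^*\mu=c\mu$ on $U_i$ for some $c\in[1/d,1]$. By Montel's theorem and Theorem \ref{th.Levin}, every sequence in $\Sigma$ has a constant subsequence. Thus $\Sigma$ is finite.

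Let $Q\in E_n$. Lemma \ref{lm.sheet} with $C=\CC$, $X=Q$, $Y=R^n$ and $\kappa=0$ gives a branch $\xi$ of $Q^{-1}$ on some $U_i$ such that $\sigma=R^n\circ\xi$ omits $0,1,\infty$. From $Q^*\mu=\deg(Q)\mu$ we get $\xi^*\mu=\mu/\deg(Q)$, and so
$$\sigma^*\mu=\frac{d^n}{\deg Q}\,\mu.$$
Hence $\sigma\in\Sigma$. The irreducible algebraic curve
$$\Gamma_Q=\{(Q(z),R^n(z)):z\in\CC\}\subset\CC\times\CC$$
contains the graph of $\sigma$, so it is the Zariski closure of this graph. Therefore, as $n$ and $Q$ vary, only finitely many curves $\Gamma_1,\dots,\Gamma_r$ occur.

Each $\Gamma_l$ is rational. Let $(A_l,B_l):\CC\to\Gamma_l$ be its normalization; the maps $A_l$ and $B_l$ are non-constant. If $Q\in E_n$ and $\Gamma_Q=\Gamma_l$, then $(Q,R^n)$ lifts to the normalization, that is,
$$Q=A_l\circ W,\qquad R^n=B_l\circ W$$
for some $W\in Rat$. For fixed $n$ and $l$, the second equality is a polynomial equation for $W$ of degree at most $\deg B_l$ over the field $\C(z)$. It has at most $\deg B_l$ solutions, and $W$ determines $Q$. So we may take $M=\sum_l\deg B_l$.
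\end{proof}

\begin{proof}[Proof of Theorem \ref{th.right}]
Proposition \ref{pr.count} has the following consequence.
\begin{itemize}
\item[$(*)$] For every $L>1$, the number of $Q\in E(R)$ with $x\leq\deg Q<Lx$ is bounded independently of $x\geq1$.
\end{itemize}

(2) implies (5) and (7). Let $S'$ be any subsemigroup of $E(R)$. If all its elements are injective, then $S'$ is finite by $(*)$. Otherwise take any $P\in S'$ of degree $e\geq2$ and put
$$S'_n=\{Q\in S':e^n\leq\deg Q<e^{n+1}\}.$$
The map $Q\mapsto Q\circ P$ sends $S'_n$ injectively into $S'_{n+1}$. The numbers $\card(S'_n)$ are bounded by $(*)$, so this map is bijective for all $n$ from some $n_0$ on. Hence $S'=\{X\circ P^k:X\in F,\ k\geq0\}$ with $F=S'_0\cup\dots\cup S'_{n_0}$ finite. This proves (7), and the choice $S'=S$, $P=R$ proves (5).

(5) implies (6). The set $F\cup\{R\}$ generates $S$. If $L$ is the largest degree of a generator, then words of length at most $n$ have degree at most $L^n$. By (5) there are $O(n)$ such elements, and $R,\dots,R^n$ are among them.

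Each of (6) and (7) implies (3), because a free semigroup of rank $2$ has exponential growth and contains subsemigroups which are not finitely generated.

(3) implies (2). This is known from \cite{BHPT}; we give a ping-pong argument like those used for heights in \cite{BHPT} and \cite{BeaTits}. If (2) fails, then by \eqref{eq.factor} there is a non-injective $Q\in S$ with $\mu_Q\neq\mu_R$. Take disjoint balls $V_Q,V_R\subset\M$ centered at these measures. For large $n$, the operators $T_Q^n$ and $T_R^n$ send $V_Q\cup V_R$ into $V_Q$ and $V_R$, respectively. So a word in $Q^n,R^n$ ending in $Q^n$ and a word ending in $R^n$ define different maps. By right cancellativity and comparison of degrees, $\langle Q^n,R^n\rangle$ is free.

(2) implies (1). The sets $\Phi_n=\{Q\in S:\deg Q<n\}$ are finite and $\card(\Phi_n)\to\infty$. For $s\in S$, right multiplication by $s$ is injective, and $\card(\Phi_ns\setminus\Phi_n)$ is bounded in $n$ by $(*)$. Hence every weak$^*$ accumulation point of the uniform distributions on $\Phi_n$ is a right invariant mean.

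We already know that (1) implies (4). It remains to show that (4) implies (2), and we consider two cases.

First assume that some non-injective $A\in S$ has no totally ramified point. Let $s\in S$. Then $W=A\circ s$ has no totally ramified point either. By (4), there are $X_n,Y_n\in S$ with $X_n\circ A^n=Y_n\circ W^n$, and thus
$$T_A^n(T_{X_n}\mu_R)=T_W^n(T_{Y_n}\mu_R).$$
Theorem \ref{th.Lyubich} gives $\mu_A=\mu_W$, so $s\in E(A)$ by \eqref{eq.factor}. Hence $S\subset E(A)$, and $E(A)=E(R)$ because $R\in S$.

Now assume that every non-injective element of $S$ has a totally ramified point. If $x$ is such a point for $R^3$, then $x$, $R(x)$ and $R^2(x)$ are totally ramified for $R$. Two of them coincide, so $R$ has a cycle of totally ramified points. Since $R$ is not conjugate to $z^{\pm d}$, this cycle is a fixed point, and after conjugating $S$ we may assume that $R$ is a polynomial. Then $\infty$ is the only totally ramified point of $R^2$, since a finite one would be a second totally ramified fixed point of $R$. For $s\in S$, the totally ramified point of $R^2\circ s\circ R^2$ must therefore be $\infty$. It follows that $s$ is totally ramified at $\infty$ and $s(\infty)=\infty$. So $S$ consists of polynomials. Its non-injective elements form a right reversible semigroup, as one sees by composing a relation $X\circ a=Y\circ b$ with $R$ on the left. Theorem \ref{th.poly} and \eqref{eq.factor} now give (2).
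\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.ER}]
If $R$ is non-exceptional, apply Theorem \ref{th.right} to $S=E(R)$. If $R$ is exceptional, then for every prime $p$ the semigroup $E(R)$ contains a map of degree $p$ or $p^2$. Up to conjugacy, this is $z^p$, the Chebyshev polynomial of degree $p$, or the Latt\`es map induced by multiplication by $p$. In a finitely generated semigroup, only finitely many primes divide the degrees of the elements.
\end{proof}

Next we deduce Theorem \ref{th.left} from Theorem \ref{th.curves}, which is proved afterwards and independently.

\begin{proof}[Proof of Theorem \ref{th.left}]
Fix a non-exceptional $R\in S$. For every semigroup, (1) implies (2) and (2) implies (3).

(3) implies (4). Let $Q\in S$ be non-injective. For every $n$ there are $X_n,Y_n\in S$ with $R^n\circ X_n=Q^n\circ Y_n$. By Theorem \ref{th.curves} with $C_n=\CC$, the map $Q$ has a common iterate with $R$. This gives (4).

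(4) implies (5). Maps with a common iterate have the same measure of maximal entropy, so $S\subset E(R)$ by \eqref{eq.factor}. Thus $S$ satisfies all the conditions of Theorem \ref{th.right}, and in particular it is finitely generated. For $s\in S$, the map $sR$ has an iterate equal to some $R^k$, and hence commutes with $R^k$. Cancelling $R$ on the right, we get $sR^k=R^ks$. Applying this to a finite set of generators, we find an iterate $P$ of $R$ which is central in $S$.

Let $G$ be the set of formal fractions $sP^{-k}$ with $s\in S$ and $k\geq0$, where $sP^{-k}=tP^{-l}$ means $sP^l=tP^k$. Since $P$ is central and can be cancelled, $G$ is a monoid containing $S$. For $s\in S$, the map $Rs$ has a common iterate with $P$, so $ts=P^k$ for some $t\in S$ and $k\geq1$. Hence every element of $G$ has a left inverse, and $G$ is a group. By part (5) of Theorem \ref{th.right}, the cyclic subgroup generated by $P$ has finite index in $G$.

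(5) implies (6), since a virtually cyclic group has at most linear growth.

(6) implies (3). If $aS\cap bS=\emptyset$, then the left multiplications by $a$ and $b$ are injective maps of $S$ with disjoint images. So $\langle a,b\rangle$ is free of rank $2$.

Finally, we show that (4) implies (1) and $LIM(S)=RIM(S)$. Let $G$ and $P$ be as above. The degree extends to a homomorphism $G\to\mathbb{Q}_{>0}$ which is injective on the subgroup generated by $P$. So its kernel $K$ is finite and its image is infinite cyclic. We obtain a surjective homomorphism $\pi:G\to\Z$ with kernel $K$ and $\pi(P)>0$. Each of the finitely many $g\in G$ with $0\leq\pi(g)<\pi(P)$ satisfies $gP^j\in S$ for all large $j$. Hence
\begin{equation}\label{eq.tail}
\pi^{-1}(k)\subset S\quad\text{for all large }k.
\end{equation}

We regard a mean on $S$ as a mean on $G$ giving mass one to $S$. Since $S$ generates the group $G$, such a mean is left (right) invariant on $S$ exactly when it is left (right) invariant on $G$. For a bounded function $\varphi$ on $G$, let $\overline\varphi(k)$ be its average over the finite set $\pi^{-1}(k)$. If a mean $m$ on $G$ is invariant on either side, then averaging over $K$ on that side gives
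\begin{equation}\label{eq.mean}
m(\varphi)=m_0(\overline\varphi),
\end{equation}
where $m_0=\pi_*m$ is a translation invariant mean on $\Z$. Conversely, for each translation invariant $m_0$, formula \eqref{eq.mean} defines a two-sided invariant mean, because translating $\varphi$ on either side translates $\overline\varphi$. Thus $LIM(S)=RIM(S)$. If $m_0$ is a Banach limit at $+\infty$, then $m(S)=1$ by \eqref{eq.tail}. So $S$ is amenable.
\end{proof}

For Theorem \ref{th.curves} we need a lemma and a proposition. Put $\D_r=\{|z|<r\}$ and $\D=\D_1$.

\begin{lemma}\label{lm.branches}
Let $R$ be non-exceptional and let $U$ be an open set meeting $J(R)$. There is a holomorphic coordinate, identifying an open subset of $U$ with $\D_2$, in which $0\in J(R)$ and the following holds. For some $\ell\geq1$ there are univalent maps $\phi_1,\phi_2:\D\to\D_{1/2}$ with disjoint images, and constants $\theta,\rho_1,\rho_2$, such that $R^\ell\circ\phi_i=Id$ and
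$$0<\theta\leq|\phi_1'|\leq\rho_1<\rho_2\leq|\phi_2'|\leq\tfrac12\quad\text{on }\D.$$
\end{lemma}

\begin{proof}
Call a periodic point \textit{good} if it is repelling and does not lie in the forward orbit of a critical point. All but finitely many periodic points are good. Choose a good point $p\in U$ and, by Theorem \ref{th.exponents}, a good point $q$ with a different characteristic exponent. Let $P$ be an iterate of $R$ fixing both. Its multipliers at these points satisfy $|\lambda_p|\neq|\lambda_q|$. In linearizing coordinates at $p$ and $q$, the local inverses of $P$ are $\alpha(z)=z/\lambda_p$ and $\beta(w)=w/\lambda_q$. Let $V$ be a round disc centered at $q$ in the coordinate $w$.

The backward orbits of $p$ and $q$ are dense in $J(R)$ and contain no critical points. So there is a univalent branch $\eta$ of some $P^{-a}$, defined near $p$, with $\eta(p)\in V$. Rescale $z$ so that $\D_2$ lies in $U$ and in the domains of $z$ and $\eta$, and so that $\eta(\D_2)\subset V$. There is also a univalent branch $\gamma$ of some $P^{-b}$, defined near $q$, with $\gamma(q)\in\D_{1/2}$. Here $\gamma(q)\neq0$, because $P^b(p)=p\neq q$.

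For large $k$, the maps $\alpha^{a+b+k}$ and $\gamma\circ\beta^k\circ\eta$ are univalent branches of $P^{-(a+b+k)}$ on $\D$. They converge uniformly to the distinct constants $0$ and $\gamma(q)$. The moduli of their derivatives are comparable to $|\lambda_p|^{-k}$ and $|\lambda_q|^{-k}$, with constants independent of $k$ and of the point of $\D$. For $k$ large enough these two maps, in a suitable order, are the required $\phi_1$ and $\phi_2$.
\end{proof}

\begin{proposition}\label{pr.approx}
Let $R$ be non-exceptional, let $\nu\in\M$ and put $\nu_n=T_R^n\nu$. Let $U$ be an open set meeting $J(R)$, and let $\tau_j:U\to\CC$ be holomorphic maps converging locally uniformly to the identity. Assume that
$$\tau_j^*\mu_R=b_j\,\nu_{n_j}\quad\text{on }U,$$
where $b_j\to1$ and $n_j\to\infty$. Then $\nu=\mu_R$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_R$ and $d=\deg R$, and suppose that $\nu\neq\mu$. We work in the coordinate of Lemma \ref{lm.branches}. For large $j$ the function $h_j(z)=\tau_j(z)-z$ is holomorphic on $\D_{3/2}$, and
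$$\varepsilon_j=\sup_{\D}\,(|h_j|+|h_j'|)\longrightarrow0.$$
We have $J(R)\subset R^r(\D_{1/2})$ for all large $r$. Passing to a subsequence, we may assume that $n_j=r+\ell N_j$ for one such $r$, where $N_j\to\infty$.

For a word $w=i_1\dots i_k$ in the letters $1,2$, of length $|w|=k\geq0$, put
$$\phi_w=\phi_{i_1}\circ\dots\circ\phi_{i_k},\qquad\psi_w=\frac{\phi_w-\phi_w(0)}{\phi_w'(0)},\qquad t_j(w)=\frac{h_j(\phi_w(0))}{\phi_w'(0)}.$$
The number $t_j(w)$ measures how far $\tau_j$ moves the disc $\phi_w(\D)$, relative to the size of that disc. We will show that $|t_j(w)|$ stays away from $0$ and $\infty$ for $|w|=N_j$, and then that holomorphic functions cannot behave in this way.

\medskip
\textit{Step 1. Rescaling.} The maps $\psi_w$ belong to the compact family $\mathcal U$ of univalent functions $\psi$ on $\D$ with $\psi(0)=0$ and $\psi'(0)=1$. By Koebe's theorems, $|\psi|\leq2$ and $|\psi'|\geq1/7$ on $\D_{1/2}$ for $\psi\in\mathcal U$. Since $h_j$ is $\varepsilon_j$-Lipschitz on $\D$,
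\begin{equation}\label{eq.almost}
\left|\frac{h_j(\phi_w(z))}{\phi_w'(0)}-t_j(w)\right|\leq2\varepsilon_j\qquad\text{for }z\in\D_{1/2}.
\end{equation}
Take $z=\phi_i(0)$ and note that $\phi_{wi}'(0)=\phi_w'(0)\,\psi_w'(z)\,\phi_i'(0)$. We get
\begin{equation}\label{eq.step}
|t_j(wi)|\leq\frac7\theta\,\bigl(|t_j(w)|+2\varepsilon_j\bigr),\qquad i=1,2.
\end{equation}

By the Koebe one-quarter theorem, there is $\delta>0$ such that $\psi(z)+t\in\psi(\D_{3/4})$ whenever $\psi\in\mathcal U$, $z\in\D_{1/2}$ and $|t|\leq2\delta$. For such $\psi$ and $t$ define
$$\Theta_{\psi,t}=\psi^{-1}\circ(\psi+t):\D_{1/2}\to\D_{3/4}.$$
This map is the identity only for $t=0$, and it tends to the identity as $t\to0$, uniformly in $\psi$. By Theorem \ref{th.Levin}, we may decrease $\delta$ so that
\begin{equation}\label{eq.gap}
\Theta_{\psi,t}^*\mu\neq\mu|_{\D_{1/2}}\qquad\text{for all }\psi\in\mathcal U\text{ and }0<|t|\leq\delta.
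\end{equation}

We claim the following.

\smallskip
\textit{Suppose that, along a subsequence, $v_j$ are words of length $k_j\leq N_j$ such that $t_j(v_j)\to t$ with $|t|\leq\delta$, and $\nu_{n_j-\ell k_j}\to\lambda$ weakly. Then $\Theta_{\psi,t}^*\mu=\lambda$ on $\D_{1/2}$ for some $\psi\in\mathcal U$.}
\smallskip

Indeed, we may assume that $\psi_{v_j}\to\psi\in\mathcal U$. By \eqref{eq.almost}, the maps
$$\widetilde\tau_j=\psi_{v_j}^{-1}\circ\left(\psi_{v_j}+\frac{h_j\circ\phi_{v_j}}{\phi_{v_j}'(0)}\right):\D_{1/2}\to\D_{3/4}$$
are defined for large $j$ and converge to $\Theta_{\psi,t}$. They satisfy $\phi_{v_j}\circ\widetilde\tau_j=\tau_j\circ\phi_{v_j}$. As $\phi_{v_j}$ is an inverse branch of $R^{\ell k_j}$, we have
$$\phi_{v_j}^*\mu=d^{-\ell k_j}\mu,\qquad\phi_{v_j}^*\nu_{n_j}=d^{-\ell k_j}\nu_{n_j-\ell k_j}.$$
Therefore $\widetilde\tau_j^{\,*}\mu=b_j\nu_{n_j-\ell k_j}$ on $\D_{1/2}$, and the claim follows from \eqref{eq.cont}.

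\medskip
\textit{Step 2. There is $L\geq1$ such that, for all large $j$,}
\begin{equation}\label{eq.two}
L^{-1}|\phi_w'(0)|\leq|h_j(\phi_w(0))|\leq L\,|\phi_w'(0)|\qquad\textit{whenever }|w|=N_j.
\end{equation}

If there is no such lower bound, then $t_j(w_j)\to0$ along a subsequence, for some words with $|w_j|=N_j$. The claim, with $v_j=w_j$, $t=0$ and $\lambda=\nu_r$, gives $\mu=\nu_r$ on $\D_{1/2}$. In other words, $(R^r)^*\mu=(R^r)^*\nu$ on $\D_{1/2}$. Since the measures have no atoms, $\mu=\nu$ on the open set $R^r(\D_{1/2})$. This set contains $J(R)$, so it has full mass for both measures. Hence $\mu=\nu$, contrary to our assumption.

If there is no such upper bound, then $|t_j(w_j)|\to\infty$ along a subsequence, for some words with $|w_j|=N_j$. The empty word satisfies $|t_j(\emptyset)|\leq\varepsilon_j\leq\delta$ for large $j$. Let $v_j$ be the longest initial segment of $w_j$ with $|t_j(v_j)|\leq\delta$, and let $k_j=|v_j|$. By \eqref{eq.step}, we have $N_j-k_j\to\infty$ and
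$$\frac{\theta\delta}{7}-2\varepsilon_j\leq|t_j(v_j)|\leq\delta.$$
So, along a further subsequence, $t_j(v_j)\to t$ with $0<|t|\leq\delta$. Also $\nu_{n_j-\ell k_j}\to\mu$, because $n_j-\ell k_j\to\infty$. The claim now contradicts \eqref{eq.gap}. This proves \eqref{eq.two}.

\medskip
\textit{Step 3. The estimate \eqref{eq.two} is impossible.} Take $j$ large and write $h=h_j$, $N=N_j$. Then $|h|<1$ on $\D$, and by \eqref{eq.two} there is $x\in\D_{1/2}$ with $|h(x)|\geq\theta^N/L$. Let $Z$ be the number of zeros of $h$ in $\D_{1/2}$. For $a\in\D_{1/2}$ we have $|x-a|/|1-\overline ax|\leq4/5$. Dividing $h$ by the Blaschke factors of these zeros and using the maximum principle, we obtain
$$\theta^N/L\leq|h(x)|\leq(4/5)^Z.$$
Hence $Z=O(N)$, with a constant independent of $j$.

Let $k=\lceil\sqrt N\rceil$. For large $j$ we have $2^k>Z$ and $2k<N$. The $2^k$ sets $\phi_u(\D)$ with $|u|=k$ are pairwise disjoint and lie in $\D_{1/2}$, so one of them contains no zero of $h$. For this $u$, the function
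$$H=-\log|h\circ\phi_u|$$
is positive and harmonic on $\D$. Consider the points
$$x_i=\phi_1^{\,k}\circ\phi_i^{\,N-2k}(0),\qquad i=1,2.$$
They lie in $\D_{1/2}$ and $|x_1-x_2|\leq2^{-k}$. By Harnack's inequality, $H(x_1)/H(x_2)\to1$ as $j\to\infty$.

On the other hand, $\phi_u(x_i)=\phi_{w_i}(0)$, where $w_i$ is the word of length $N$ made of $u$, then $k$ letters $1$, then $N-2k$ letters $i$. We have $|\phi_{w_1}'(0)|\leq\rho_1^{N-2k}$ and $|\phi_{w_2}'(0)|\geq\theta^{2k}\rho_2^{N-2k}$. So \eqref{eq.two} gives
$$H(x_1)\geq N\log(1/\rho_1)-O(\sqrt N),\qquad H(x_2)\leq N\log(1/\rho_2)+O(\sqrt N).$$
Therefore
$$\liminf_{j\to\infty}\frac{H(x_1)}{H(x_2)}\geq\frac{\log(1/\rho_1)}{\log(1/\rho_2)}>1.$$
This contradiction shows that $\nu=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.curves}]
Let $d=\deg R$, $e=\deg Q$ and
$$c_j=\frac{d^{n_j}}{e^{m_j}}=\frac{\deg Y_j}{\deg X_j}.$$
First we balance the degrees. If $c_j>1$, we replace $(X_j,n_j)$ by $(R\circ X_j,n_j-1)$ repeatedly until $c_j\leq1$. If instead $c_j\leq1/e$, we replace $(Y_j,m_j)$ by $(Q\circ Y_j,m_j-1)$ repeatedly until $c_j>1/e$. The functional equation is preserved, and now
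$$\frac1{\max\{d,e\}}<c_j\leq1,\qquad\mathrm{genus}(C_j)\leq\kappa\deg X_j.$$
For each $j$ at most one of the two exponents has changed. By the bounds on $c_j$, both still tend to infinity.

Fix more than $4\kappa+7$ disjoint discs meeting $J(R)$ and apply Lemma \ref{lm.sheet}. After passing to a subsequence, there are inverse branches $\xi_j$ of $X_j$ on one of these discs, say $U$, such that the maps $\sigma_j=Y_j\circ\xi_j$ omit $0,1,\infty$. By Montel's theorem we may assume that $\sigma_j\to\sigma$ locally uniformly, and also that $c_j\to c>0$. We have
\begin{equation}\label{eq.local}
Q^{m_j}\circ\sigma_j=R^{n_j}\quad\text{on }U.
\end{equation}
Pulling back $\mu_Q$ by both sides gives
\begin{equation}\label{eq.pull}
\sigma_j^*\mu_Q=c_j\,T_R^{n_j}\mu_Q\quad\text{on }U.
\end{equation}
In the limit $\sigma^*\mu_Q=c\mu_R$ on $U$, by \eqref{eq.cont}. So $\sigma$ is not constant, and it is injective near some point of $J(R)\cap U$. On a small disc about this point, the maps $\tau_j=\sigma^{-1}\circ\sigma_j$ are defined for large $j$, converge to the identity, and satisfy
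$$\tau_j^*\mu_R=\frac1c\,\sigma_j^*\mu_Q=\frac{c_j}c\,T_R^{n_j}\mu_Q.$$
By Proposition \ref{pr.approx}, $\mu_Q=\mu_R$.

Now \eqref{eq.pull} reads $\sigma_j^*\mu_R=c_j\mu_R$, so $\sigma_j=\sigma$ for all large $j$ by Theorem \ref{th.Levin}. Choose two such indices $i,j$ with $n_j>n_i$ and $m_j>m_i$. By \eqref{eq.local},
$$R^{n_j}=Q^{m_j-m_i}\circ Q^{m_i}\circ\sigma=Q^{m_j-m_i}\circ R^{n_i}$$
on $U$, and hence the outer terms agree on $\CC$. Cancelling $R^{n_i}$ on the right gives $R^{n_j-n_i}=Q^{m_j-m_i}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.orbits}]
When both maps are exceptional, the statement is proved in \cite{PakTame} (see \cite[Section 4]{PakProb}). So we may assume that $R$ is non-exceptional, and we argue as in \cite[Lemma 4.4]{PakTame}. The two maps and the two orbits are defined over a finitely generated subfield $k\subset\C$. Fix $n$. All but finitely many common points of the orbits have the form $R^n(x)=Q^n(y)$, with $x$ and $y$ in the respective orbits. Hence some irreducible component of the curve $R^n(x)=Q^n(y)$ has infinitely many $k$-points. By Faltings' theorem for finitely generated fields \cite{Faltings}, its normalization $C_n$ has genus at most one. The coordinate projections $X_n,Y_n:C_n\to\CC$ are non-constant and satisfy $R^n\circ X_n=Q^n\circ Y_n$. Theorem \ref{th.curves} with $\kappa=1$ finishes the proof.
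\end{proof}

\end{document}
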